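# On the ferromagnetic ground state of planar electrons with unscreened Coulomb repulsion and kagome periodicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the many-electron Schrödinger operator on a two-dimensional torus, with a periodic potential, no magnetic field, and a bounded spin-independent repulsion decaying like $1/|y|$. For every small coupling constant, we construct an open set of periodic potentials for which the $N$-electron ground states form one multiplet of total spin $N/10$, however large the torus is. Following the reduction used by Kerdelhué and Royo-Letelier for one particle in kagome wells, we compare the problem with a Hubbard model having a flat band. We then prove that its ferromagnetism survives the remainder, although the Coulomb interaction is not summable and the spin excitations have no uniform gap.

## 1. Introduction

Let $\mathcal L$ be a lattice in $\mathbb R^2$ and $\mathbb T_L=\mathbb R^2/L\mathcal L$. We consider on $\bigwedge^N L^2(\mathbb T_L;\mathbb C^2)$ the operator

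$$H_L=\sum_{i=1}^N\big(-\Delta_i+V(y_i)\big)+g\sum_{i<j}w_L(y_i-y_j),\tag{1.1}$$

where $V$ is real and $\mathcal L$-periodic, and $w_L$ is the periodization of a repulsion $w$. No term acts on the spins. Our goal is to show that the total spin of the ground states can nevertheless be proportional to $N$, at fixed density and for all $L$.

**Hypothesis 1.1.** *The function $w$ is continuous, even and nonnegative, $w(0)>0$, and*
$$w(y)=|y|^{-1}+O(|y|^{-3})\quad\text{as }|y|\to\infty.$$

We take
$$w_L(y)=\sum_{n\in L\mathcal L}\Big(\tfrac12w(y+n)+\tfrac12w(y-n)-w(n)\Big).\tag{1.2}$$
The series converges absolutely. Adding a constant to $w_L$, or a uniform neutralizing background, only shifts the spectrum.

The derivation of ferromagnetism from the Pauli principle and electrostatic repulsion, in a realistic quantum model, is one of Simon's problems of 1984 ([Sim84]). On the line it is impossible ([LM62]). The published positive results that we know concern lattice models:

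- Lieb ([Lie89]), Mielke ([Mie91]) and Tasaki ([Tas92]) treated Hubbard models with a flat band.
- Tasaki proved stability against one spin flip for general small changes of the hopping ([Tas96]).
- The true ground states were found for special dispersive models in [Tas03, TU03]. Recent results on specially structured models include [KNKA26, KM26].

Tasaki singles out the passage to electrons in continuous space as a difficult open problem ([Tas03], §3.3).

The range of the Coulomb force is a second obstacle. The general stability theorems for ground states ([Yar06, BHM10, MZ13, DS19, DFP21, LL23]) assume a gap and an interaction that is at least summable. In the plane, neither the potential $|y|^{-1}$ nor the field $|y|^{-2}$ is summable.

We prove the following.

**Theorem 1.2.** *Under Hypothesis 1.1, there is $g_0>0$ such that for every $g\in(0,g_0)$ there exist a triangular lattice $\mathcal L$, a smooth $\mathcal L$-periodic potential $V_0$ and $\delta>0$ with the following property. If $V$ is $\mathcal L$-periodic, $\|V-V_0\|_\infty\le\delta$, $L\ge3$ and $N=15L^2$, then the ground states of $H_L$ form exactly one multiplet, of total spin*
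$$S=\tfrac32L^2=N/10.$$

A layer of thickness $b$ is commonly modelled by the repulsion $(b^2+|y|^2)^{-1/2}$. A dilation turns this into $w(y)=(1+|y|^2)^{-1/2}$ with $g=b$. Hence we have:

**Corollary 1.3.** *The conclusion of Theorem 1.2 holds with $g=1$ and $w(y)=(b^2+|y|^2)^{-1/2}$, for every sufficiently small $b>0$.*

**Remark 1.4.** These results answer the question at zero temperature, for a layer and a potential of our choice. They do not cover three-dimensional crystals, potentials created by point nuclei, or a repulsion which is singular at the origin.

Let us explain the method. Following [HS84, Car90], Kerdelhué and Royo-Letelier ([KR14]) project the ground states of single wells on the low lying spectral space, and orthonormalize them without losing the symmetries. For kagome wells they obtain a discrete model with flat bands, and they observe that these bands need not stay flat for the Schrödinger operator. We use their reduction for a decorated kagome lattice, and show that the ferromagnetism caused by the flat band does persist.

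The remainder is removed by unitary conjugations commuting with the spin. Local conjugations followed by a relative bound are used for gapped systems in [BHM10, MZ13, DFP21]. The new point is the treatment of the electric field. The field of two distant opposite charges is bounded in $\ell^2$ but not in $\ell^1$. We therefore regard the fields as variables, and eliminate the terms of order zero and one in them, as Kolmogorov does with the actions ([Kol54]). What remains is quadratic, so the $\ell^2$ bound suffices.

**Outline of the article.**

- In Section 2 we prove a general stability theorem for lattice fermions with Coulomb forces.
- In Section 3 we study the Hubbard model on the triangular kagome lattice.
- In Section 4 we construct the potential and reduce the one-particle operator.
- In Section 5 we reduce the many-particle operator and prove Theorem 1.2.

## 2. Stability of a multiplet under Coulomb forces

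### 2.1 The setting

Let $\Lambda=(\mathbb Z/L\mathbb Z)^2$, with graph distance $|x-z|$ and balls $\Lambda(x,r)$. Let $\nabla$ be the forward difference operator, from functions on sites to functions on edges.

Each site carries a copy of an orbital space $\mathfrak c\oplus\mathfrak a\oplus\mathfrak v$, whose summands we call core, active and virtual. The space $\mathfrak v$ may have infinite dimension. In this section the constants $C$ depend only on $n_0=\dim\mathfrak c+\dim\mathfrak a<\infty$.

We write $\mathcal F_Y$ for the Fock space of spin-$\frac12$ fermions over $Y\subset\Lambda$, and $\mathcal F=\mathcal F_\Lambda$. Even operators on $\mathcal F_Y$ also act on $\mathcal F$. The translate of an operator $A$ by $z$ is $A^z$.

Let $\Omega_Y$ be the state with full core orbitals, one up electron in each active orbital, and no virtual electron. Put $\Omega=\Omega_\Lambda$. We identify $u\in\mathcal F_Y$ with $u\wedge\Omega_{\Lambda\setminus Y}$. Let $P_Y$ be the projection on the spin multiplet of $\Omega_Y$. Then $P_Y\le P_{Y'}$ if $Y'\subset Y$.

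Let $N_x^{\mathfrak c},N_x^{\mathfrak a},N_x^{\mathfrak v}$ be the number operators at $x$, and $N_x$ their sum. The charge $Q_x$ is $N_x$ minus its value on $\Omega$. Let $n_x$ count the core holes and the virtual electrons at $x$.

Consider a Slater determinant of basis orbitals with the same numbers of up and down electrons as $\Omega$. Each displaced up electron goes to a virtual orbital, and each displaced down electron leaves the core. Therefore

$$\text{it differs from }\Omega\text{ in at most }2\textstyle\sum_xn_x\text{ spin-orbitals.}\tag{2.1}$$

**Hypothesis 2.1.**

A. *The self-adjoint operators $K_x$ on $\mathcal F_x$ are translates of each other. They commute with the spin and with the three number operators, satisfy $K_x\ge n_x$, and vanish where $n_x=0$. A function $M_x$ of $N^{\mathfrak v}_x$, the same for all $x$, satisfies $(N_x^{\mathfrak v})^2\le M_x\le K_x$.*

B. *The real convolution operator $\mathcal C\ge0$ on $\ell^2(\Lambda)$ satisfies $\|\nabla\mathcal C\|_{\ell^2\to\ell^2}\le1$ and $\|\mathcal E\|_{\ell^1\to\ell^1}\le1$, where $\mathcal E=\nabla\mathcal C\nabla^*$.*

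We write $K_Y,M_Y$ for the sums over $Y$, and $K=K_\Lambda$. The Coulomb energy and the field are
$$H_C=\tfrac12\langle Q,\mathcal CQ\rangle,\qquad E=\nabla\mathcal CQ.$$
They commute with all $K_x$ and $P_Y$. Moreover
$$\sum_eE_e^2\le\sum_xQ_x^2\le C\sum_x(K_x+1-P_x).\tag{2.2}$$

### 2.2 Interactions depending on the field

For $X\subset\Lambda$, let $\mathcal G_X$ be the group acting by an independent element of $U(2)$ on the spinors of each connected component of $X$. We introduce one real variable $\xi_e$ for each edge.

**Definition 2.2.** A *term* consists of a nonempty set $X$, integer functions $j,\tau$ on the edges with $|j|\le\tau$, an integer $s\ge\max(|X|,\|\tau\|_1)$, and a finite sum $A(\xi)=\sum_iA_i(\xi)$ of *pieces*.

Each piece has a support $Y_i\subset X$. It is a finite sum of functions $\xi^\beta e^{ik\cdot\xi}$ multiplied by operators on $\mathcal F_{Y_i}$. These operators and their adjoints are defined on $\operatorname{Dom}K_{Y_i}$. We require that:

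1. only variables with $\tau(e)\ge1$ occur, and $|k_e|\le\tau(e)$;
2. each piece commutes with $\mathcal G_X$;
3. all pieces change the numbers $N_x^{\mathfrak c},N_x^{\mathfrak a},N_x^{\mathfrak v}$ by the same fixed integers, called the *shift*, and they change $Q$ by $\nabla^*j$.

The set $X$ need not be connected. A term defines an operator $A(E)$, with the functions of $E$ placed on the right. Adjoints and products are given by
$$A^\dagger(\xi)=A(\xi-\mathcal Ej)^*,\qquad(AB)(\xi)=A(\xi+\mathcal Ej_B)B(\xi).$$
For the adjoint, $j$ changes sign. For the product, we take the unions of the sets and the sums of $j,\tau,s$. Note that $\|\mathcal Ej\|_2\le\|\mathcal Ej\|_1\le s$.

Put $|\xi|_\tau^2=\sum_{\tau(e)\ge1}\xi_e^2$. For a piece with support $Y$, define
$$G(\xi)=(1+|\xi|_\tau^2+M_Y)^{1/2}(1+|\xi|_\tau^2+K_Y)^{1/2},$$
$$|A_i|=\sup_\xi\max\big(\|A_i(\xi)G(\xi)^{-1}\|,\ \|A_i^\dagger(\xi)G(\xi)^{-1}\|\big).$$

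We have $G(\xi+\eta)\le2(1+|\eta|^2)G(\xi)$. On functions with frequencies in $[-\tau,\tau]$, differentiation is convolution with $\tau^2\psi(\tau\,\cdot)$ for a fixed Schwartz function $\psi$. This gives the Bernstein inequalities
$$\|(\partial_eA_i)G^{-1}\|\le C\tau(e)|A_i|,\qquad\|(\partial_e\partial_{e'}A_i)G^{-1}\|\le C\tau(e)\tau(e')|A_i|.\tag{2.3}$$
We deduce
$$\big\|\big(A_i(\xi)-A_i(0)-\xi\cdot\partial A_i(0)\big)\Omega\big\|\le Cs^2|A_i|\,|\xi|_\tau^2.\tag{2.4}$$
For $|\xi|_\tau\le1$ this is Taylor's formula. Otherwise it follows from $G(\xi)\Omega=(1+|\xi|^2_\tau)\Omega$.

A term is *normal* if $A(\xi)\Omega$ and $A^\dagger(\xi)\Omega$ are $O(|\xi|^2)$ at $\xi=0$. This is a condition on the sum of the pieces.

An *interaction* $\Phi$ is a countable family of terms. We use the same letter for the operator $\sum_{A\in\Phi}\sum_{z\in\Lambda}A^z(E)$, and we set
$$\|\Phi\|_{\kappa,k}=\sum_{A\in\Phi}\sum_is^ke^{\kappa(s+|Y_i|)}|A_i|,\qquad\|\Phi\|_\kappa=\|\Phi\|_{\kappa,0}.$$
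We call $\Phi$ normal if all its terms are normal, and symmetric if it is stable under $\dagger$.

For fixed $L$, an interaction with $\|\Phi\|_0<\infty$ is bounded from $\operatorname{Dom}K$ to $\mathcal F$. At fixed particle number it is $K^{1/2}$-bounded. Thus the Hamiltonians below are self-adjoint on $\operatorname{Dom}K$ in each number sector.

**Theorem 2.3.** *There are $\kappa_1,\delta_1>0$, depending only on $n_0$, with the following property. Assume Hypothesis 2.1. Let $Z$ be a symmetric normal interaction with $\|Z\|_{\kappa_1}\le\delta_1$. Suppose that $D=K+Z$ satisfies, for some $\gamma,p>0$,*
$$D\ge\gamma r^{-p}\sum_x\big(K_x+1-P_{\Lambda(x,r)}\big)\quad\text{for all }r\ge1.\tag{2.5}$$
*Then there is $\varepsilon_0=\varepsilon_0(n_0,\gamma,p)>0$ such that the following holds. For $\alpha\in[0,1]$ and $R$ symmetric with $\|R\|_{\kappa_1}\le\varepsilon_0$, there are $E_0\in\mathbb R$ and a unitary $\mathcal U$, commuting with particle number and spin, such that*
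$$\tfrac12D\le\mathcal U^*(D+\alpha H_C+R)\,\mathcal U-E_0-\alpha H_C\le\tfrac32D.\tag{2.6}$$
*In particular, the lowest eigenvalue of $D+\alpha H_C+R$ is isolated, with eigenspace $\mathcal U\operatorname{Ran}P_\Lambda$.*

**Remark 2.4.** When $\mathfrak a=0$ and $Z=0$, condition (2.5) holds with $p=2$. The theorem then gives a gap of at least $1/2$, uniformly in $L$, for a planar insulator with Coulomb forces.

### 2.3 Creation terms

Fix the data $X,j,\tau,s$ and a nonzero shift. A vector $u\in\mathcal F_Y$, with $Y\subset X$, is *admissible* if:

- its particle numbers are those of $\Omega$ plus the shift;
- it is a highest weight vector for $\mathcal G_X$, with the same weight as $\Omega_Y$.

If $u\neq0$, then $\sum n_x$ has a definite value $n(u)$ on $u$, and $n(u)\ge1$ by (2.1).

Let $T(u)$ be the $\mathcal G_X$-intertwiner on $\mathcal F_Y$ which sends $\Omega_Y$ to $u$ and vanishes on the orthogonal complement of the representation generated by $\Omega_Y$. This representation is irreducible, so
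$$\|T(u)\|=\|u\|,\qquad T(u)^*\Omega=0,\qquad[K,T(u)]=T(Ku),$$
the last identity holding for $u\in\operatorname{Dom}K$.

A *creation piece* is a piece $T(u)f(\xi)$, where $f=1$ (order $0$) or $f=\sin\xi_e$ (order $1$). For an interaction $O$ made of creation pieces, we define $\|O\|'_{\kappa,k}$ by using $\|u\|$ in place of $|A_i|$. Then $\|O\|_{\kappa,k}\le\|O\|'_{\kappa,k}$. We write $KO$ for the interaction obtained by replacing each $u$ by $Ku$.

**Lemma 2.5.** *A symmetric interaction $R$ can be written*
$$R=\mathrm{const}+Z'+O+O^\dagger,$$
*where $Z'$ is symmetric and normal, $O$ is made of creation pieces, and $\|Z'\|_\kappa+\|O\|'_\kappa\le C\|R\|_{\kappa,1}$.*

**Proof.** We treat each piece $A$ separately.

If the shift is zero, then $\mathcal Ej=0$. By (2.1), $A(\xi)\Omega=a(\xi)\Omega$ and $A^\dagger(\xi)\Omega=\overline{a(\xi)}\Omega$ for a scalar function $a$. Subtracting $a(0)+\xi\cdot\partial a(0)$ makes $A$ normal. The translates of what we subtracted add up to a constant, because $E$ is a gradient on the torus.

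If the shift is not zero, then $A(0)\Omega$ and $\partial_eA(0)\Omega$ are admissible. We subtract
$$T(A(0)\Omega)+\sum_eT(\partial_eA(0)\Omega)\sin\xi_e,$$
together with the adjoint of the same expression built from $A^\dagger$. The result is normal. The bounds follow from (2.3). ∎

The next lemma allows the energy of a vector to control the size of its support.

**Lemma 2.6.** *There is $\kappa_0=\kappa_0(n_0)>0$ such that, for $\kappa\ge\kappa_0$, every admissible $u\in\mathcal F_Y$ is a finite sum of admissible vectors $u_\beta\in\mathcal F_{Y_\beta}$, with the same data and shift, satisfying*
$$Y_\beta\subset Y,\qquad|Y_\beta|\le12\,n(u),\qquad\sum_\beta e^{\kappa|Y_\beta|}\|u_\beta\|\le e^{\kappa|Y|}\|u\|.$$

**Proof.** We may suppose that $n=n(u)<|Y|/12$. Decompose $u$ according to the occupation of each core and active orbital, and the number of singly occupied virtual orbitals at each site. This gives at most $C^{|Y|}$ orthogonal admissible vectors.

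Each of them lies in a space $\mathcal K\otimes(\mathbb C^2)^{\otimes r}$ with $r\le C|Y|$. The factors $\mathbb C^2$ are the spins of the singly occupied orbitals, and spin rotations act trivially on $\mathcal K$. The number $d_i$ of down spins in the $i$th component of $X$ is fixed by the weight. By (2.1), $\sum d_i\le2n$, and the occupations differ from those of $\Omega$ at no more than $2n$ sites.

By Schur–Weyl duality, the highest weight vectors of this weight in $(\mathbb C^2)^{\otimes r}$ form an irreducible representation of the permutations of the spins within each component. Its dimension $\Delta$ is at most $2^r$. It contains a unit vector $\psi$ which is a product of $\sum d_i$ singlets and of up spins. By Schur's lemma, its identity operator is $\Delta$ times the average of $|\pi\psi\rangle\langle\pi\psi|$ over these permutations $\pi$.

Thus $u$ is a sum of admissible vectors of the form $h\otimes\pi\psi$, whose norms add up to at most $C^{|Y|}\|u\|$. Each coincides with $\Omega$ outside at most $2n+4n\le|Y|/2$ sites. It suffices to take $e^{\kappa_0/2}\ge C$. ∎

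**Lemma 2.7.** *Let $A$ be a piece, and let $B$ be $T(v)f$ or its adjoint. Then*
$$\sum_z\big|[A^z,B]\big|\le Cs_As_B^3\,|A|\,\|Kv\|.$$

**Proof.** The operator $T(v)$ vanishes outside the kernel of $K_{Y_B}$. Hence, for the weight $G$ of any larger support, $\|GBG^{-1}\|\le2\|Kv\|$. This gives
$$|AB|+|BA|\le Cs_B^2|A|\,\|Kv\|.$$
We use this bound for the at most $s_As_B$ translates whose supports meet.

For disjoint supports, we have
$$[A,B](\xi)=\big(A(\xi+\mathcal Ej_B)-A(\xi)\big)B(\xi)+\big(B(\xi)-B(\xi+\mathcal Ej_A)\big)A(\xi),$$
and the adjoint has the same form. By (2.3),
$$|[A,B]|\le Cs_B^2|A|\,\|Kv\|\sum_e\big(\tau_A|\mathcal Ej_B|+\tau_B|\mathcal Ej_A|\big)(e).$$
Summed over the translates of $A$, the last sum is at most $2s_As_B$. ∎

### 2.4 The linearized equation

**Proposition 2.8.** *There is $\delta_0=\delta_0(n_0)>0$ with the following property. Let $\kappa\ge\kappa_0$ and $\mathcal N=K+\alpha H_C+Z$, where $Z$ is normal and $\|Z\|_{\kappa,3}\le\delta_0$. Let $O$ be made of creation pieces, all of order $\iota\in\{0,1\}$. Then there is $B$, made of creation pieces of order $\iota$, such that*
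$$O+[\mathcal N,B]=Z'+O_1.$$
*Here $Z'$ is normal, $O_1$ is made of creation pieces of order $1$, and $O_1=0$ if $\iota=1$. Moreover*
$$\|KB\|'_\kappa+\|Z'\|_{\kappa,-5}+\|O_1\|'_{\kappa,-5}\le C\|O\|'_\kappa.$$

**Proof.** We solve the equation up to an error $O'$ of order $\iota$, with $\|O'\|'_\kappa\le\frac12\|O\|'_\kappa$. Iterating and summing the geometric series then proves the proposition.

*(Step 1)* Let $T(u)f$ be a piece of $O$. Put $q=\nabla^*j$, $\eta=\mathcal Ej$ and $c_q=\frac12\langle q,\mathcal Cq\rangle\ge0$. Decompose $u$ by Lemma 2.6, and define
$$v_\beta=-(K+\alpha c_q)^{-1}u_\beta,\qquad\text{so that}\quad\|Kv_\beta\|\le\|u_\beta\|.$$
The terms of $B$ are the $T(v_\beta)f$. Since $[H_C,T(v_\beta)]=T(v_\beta)(c_q+j\cdot E)$, we get
$$T(u)f+\sum_\beta[K+\alpha H_C,T(v_\beta)f]=\Big(T(u)-\sum_\beta T(u_\beta)\Big)f+\alpha\sum_\beta T(v_\beta)(j\cdot\xi)f.$$

The first expression on the right is a normal term. We let its pieces keep their own supports, so its weighted norm is at most $2e^{\kappa(s+|Y|)}\|u\|$.

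The second is normal if $\iota=1$. If $\iota=0$, writing $\xi_e=\sin\xi_e+(\xi_e-\sin\xi_e)$ splits it into a contribution to $O_1$ and a normal term. These cost a factor at most $Cs^2$.

*(Step 2)* Let $v=v_\beta$, with support $Y_v$. Let $A$ be a term of $Z$, and put $F=[A^z,T(v)f]$. Since $A$ is normal and $T(v)^*\Omega=0$,
$$F^\dagger(\xi)\Omega=O(|\xi|^2),\qquad F(\xi)\Omega=f(\xi)A^z(\xi+\eta)v+O(|\xi|^2).$$
If the shift of $F$ is zero, the first relation shows that $F$ is normal, as in the proof of Lemma 2.5. Otherwise, define the admissible vectors
$$u_{i,z}=\begin{cases}A_i^z(\eta)v&\text{if }(X_A+z)\cap Y_v\ne\emptyset,\\ \big(A_i^z(\eta)-A_i^z(0)-\eta\cdot\partial A_i^z(0)\big)v&\text{otherwise,}\end{cases}$$
with supports $(Y_i+z)\cup Y_v$. In both cases $\sum_iu_{i,z}=A^z(\eta)v$. In the second case this follows from the normality of $A$.

We put the pieces $T(u_{i,z})f$ into $O'$. If $\iota=0$, we also put the pieces $T(\partial_eF_i(0)\Omega)\sin\xi_e$ into $O_1$. After subtracting all these pieces, $F$ is normal.

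By Lemma 2.7 and (2.3), the pieces of $F$ and of $O_1$ cost a factor at most $C(s_A+s_B)^5$. It remains to estimate $O'$, with no loss depending on $v$.

*(Step 3)* Let $\mu$ be $|Y_v|$ plus the value of $M_\Lambda$ on $v$. By Lemma 2.6, $\mu\le13K$ on the number sector containing $v$. Hypothesis 2.1 gives
$$\|\eta\|_2^2\le\|q\|_2^2\le C\mu.$$
Put $\eta_z=|\eta|_{\tau_A^z}$. Then $\sum_z\eta_z^2\le Cs_A\mu$.

By (2.4), the translates of the second kind contribute at most $Cs_A^3|A_i|\mu\|v\|$ to $\sum_z\|u_{i,z}\|$.

There are at most $s_A|Y_v|$ translates of the first kind. Each $M_{Y_i+z}$ has a definite value on $v$. By the Cauchy–Schwarz inequality, these translates contribute at most
$$|A_i|\Big(\sum_z(1+\eta_z^2+M_{Y_i+z})\Big)^{1/2}\Big(\sum_z\langle v,(1+\eta_z^2+K_{Y_i+z})v\rangle\Big)^{1/2}\le Cs_A|A_i|\,\|Kv\|.$$

Hence $\sum_z\|u_{i,z}\|\le Cs_A^3|A_i|\,\|u_\beta\|$. The exponential weights are submultiplicative, so
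$$\|O'\|'_\kappa\le C\|Z\|_{\kappa,3}\|O\|'_\kappa.$$
We choose $C\delta_0\le\frac12$. ∎

### 2.5 The relative bound and the iteration

**Lemma 2.9.** *Under (2.5), every symmetric normal interaction $Z'$ satisfies*
$$\pm Z'\le C\gamma^{-1}\|Z'\|_{0,p+4}\,D.$$

**Proof.** Let $A$ be a normal term, $a=\sum_i|A_i|$, and $W=A(E)+A^\dagger(E)$. Let $P$ be the product of the $P_{X'}$ over the components $X'$ of $X$, and put $P^\perp=1-P$.

With $G$ the weight for the support $X$, we have $\|W\Psi\|\le2a\|G(E)\Psi\|$. Since $W$ is symmetric, interpolation gives $\pm W\le2aG(E)$. Therefore
$$\pm P^\perp WP^\perp\le2a\,(P^\perp+|E|_\tau^2+K_X).$$

Next, irreducibility and (2.4) give $\|A(\xi)P\|=\|A(\xi)\Omega\|\le Cs^2a|\xi|_\tau^2$, and the same bound holds for $A^\dagger$. Decompose $\Psi$ according to the values of the charges. We keep one factor $|E|_\tau$ on the right of $A(E)P$ and move the other to the left.

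If $\nabla^*j=0$, the field is unchanged. Otherwise it changes by at most $s$, and the range of $A(E)P$ lies in that of $P^\perp$. So, for $\Psi'=\Psi$ or $\Psi'=P^\perp\Psi$,
$$|\langle\Psi',WP\Psi\rangle|\le Cs^3a\,\big\||E|_\tau\Psi\big\|\,\Big(\big\||E|_\tau\Psi\big\|+\|P^\perp\Psi\|\Big).$$
Altogether, $\pm W\le Cs^3a\,(P^\perp+|E|_\tau^2+K_X)$.

The set $X$ has at most $s$ components, each contained in a ball of radius $s$. We sum over the translates and apply (2.2) and (2.5). ∎

**Proof of Theorem 2.3.** *(Step 1)* Consider $\mathcal N+R$, with $\mathcal N$ symmetric and as in Proposition 2.8. Let $0<\delta<1$ and $\kappa-3\delta\ge\kappa_0$. Lowering $\kappa$ by $\delta$ absorbs a factor $s^k$ at the price $C_k\delta^{-k}$.

Split $R$ by Lemma 2.5. Apply Proposition 2.8 first to the pieces of order $0$. Then apply it to all the pieces of order $1$, including those just produced. Let $B$ be the sum of the two solutions, and put $S=B-B^\dagger$. We obtain
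$$R+[\mathcal N,S]=\mathrm{const}+Z',\qquad\|KB\|'_{\kappa-2\delta,3}+\|Z'\|_{\kappa-2\delta,3}\le C\delta^{-C}\|R\|_\kappa,$$
with $Z'$ symmetric and normal.

Write $\operatorname{ad}\Phi=[\Phi,S]$. Then
$$e^{-S}(\mathcal N+R)e^S=\mathrm{const}+\mathcal N+Z'+R',\qquad R'=\sum_{n\ge1}\Big(\frac{\operatorname{ad}^nR}{n!}+\frac{\operatorname{ad}^n(Z'-R)}{(n+1)!}\Big).$$
We apply Lemma 2.7 $n$ times, lowering $\kappa$ by $\delta/n$ each time. This gives
$$\|\operatorname{ad}^n\Phi\|_{\kappa-3\delta}\le\big(Cn\delta^{-1}\|KB\|'_{\kappa-2\delta,3}\big)^n\|\Phi\|_{\kappa-2\delta}.$$
Consequently $\|R'\|_{\kappa-3\delta}\le C\delta^{-C}\|R\|_\kappa^2$, provided $C\delta^{-C}\|R\|_\kappa\le1$.

*(Step 2)* Take $\kappa_1=\kappa_0+2$, and choose $\delta_1$ so that $\|Z\|_{\kappa_0+1,3}\le\delta_0/2$. We iterate Step 1 from $\kappa=\kappa_0+1$, with $\delta=2^{-k-3}$ at step $k\ge0$.

For small $\varepsilon_0$, the remainders tend to zero faster than any exponential of $k$. The norms of the corrections $Z'_k$ add up to at most $C\varepsilon_0$. Hence the hypothesis of Proposition 2.8 holds at every step.

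For fixed $L$, the $S_k$ are bounded on $\mathcal F$ and on $\operatorname{Dom}K$, with summable norms. So all the identities above hold on $\operatorname{Dom}K$, and the product $\mathcal U=e^{S_0}e^{S_1}\cdots$ converges. We get
$$\mathcal U^*(D+\alpha H_C+R)\,\mathcal U=E_0+D+\alpha H_C+Z_\infty,$$
where $Z_\infty$ is symmetric and normal, with $\|Z_\infty\|_{\kappa_0}\le C\varepsilon_0$. Lemma 2.9 gives (2.6) for small $\varepsilon_0$.

Finally, $D$ and $H_C\geq0$ vanish on $\operatorname{Ran}P_\Lambda$, and (2.5) gives $D\ge\gamma L^{-p}(1-P_\Lambda)$. This proves the last assertion. ∎

## 3. The triangular kagome lattice

### 3.1 The flat band

Let $\mathcal L_0$ be spanned by $b_1=(4,0)$ and $b_2=(2,2\sqrt3)$. The set $\mathcal L_0+\{b_1/2,\,b_2/2,\,(b_1+b_2)/2\}$ is a kagome lattice, made of triangles of side $2$. We call its points *corners*, and the midpoints of the sides *inner points*. Together they form the triangular kagome lattice $\Gamma$.

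Each inner point is at distance $1$ from the two ends of its side and from the two other inner points of its triangle. All other distances in $\Gamma$ are at least $\sqrt3$.

We work modulo $L\mathcal L_0$. To each $x\in\Lambda$ we assign two triangles and three corners, compatibly with translations.

Let $0<\lambda<1$. For each triangle and each of its corners $l$, define
$$\beta=\lambda\delta_l+\delta_m+\delta_{m'},$$
where $m,m'$ are the inner points of that triangle next to $l$. There are $6L^2$ such vectors. Their Gram matrix is $\mathsf G_0+\lambda^2\mathsf G_1$. Here $\mathsf G_0\ge1$ acts within each triangle, and $\mathsf G_1\ge0$ has finite range. Put
$$\mathsf A=\sum_\beta|\beta\rangle\langle\beta|.$$
Its diagonal entries are $2$ at inner points and $2\lambda^2$ at corners. Its other nonzero entries are $1$ between neighbouring inner points, and $\lambda$ between a corner and its neighbours.

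For a corner $l$, let $f_l$ take the value $1$ at $l$, the value $-\lambda/2$ at its four neighbours, and the value $\lambda/2$ at the two remaining inner points of its triangles. The $3L^2$ vectors $f_l$ are independent and orthogonal to all the $\beta$. They therefore form a basis of $\ker\mathsf A$, which is an isolated flat band. This is a weighted line graph, as in [Mie91]; for the role of odd cycles in isolating the band, see [KFSH20].

We orthonormalize the $\beta$, and separately the $f_l$, by the inverse square roots of their Gram matrices. The resulting vectors span, at each site, spaces $\mathfrak c$ and $\mathfrak a$ of dimensions $6$ and $3$.

Take $\kappa_1$ from Theorem 2.3 with $n_0=9$, and put $\kappa_2=\kappa_1+2$. The two Gram matrices are finite-range perturbations, of size $O(\lambda^2)$, of $\mathsf G_0$ and of the identity. We can thus fix $\lambda$ so small that their square roots and inverse square roots have rows summable with the weight $e^{\kappa_2|x-z|}$, uniformly in $L$. The same then holds for the change of basis.

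### 3.2 The Hubbard model

Let $c_\sigma^*(f)$ be the creation operators, and put $\pi_m=c_\uparrow^*(\delta_m)c_\downarrow^*(\delta_m)$. Define
$$H_{\rm Hub}=\sum_{\beta,\sigma}c_\sigma(\beta)c_\sigma^*(\beta)+U\sum_m\pi_m^*\pi_m.$$
If $N^{\rm low}$ counts the electrons in $\ell^2(\Gamma)$, then
$$\mathrm d\Gamma(2-\mathsf A)+U\sum_mn_{m\uparrow}n_{m\downarrow}=H_{\rm Hub}+(2+U)N^{\rm low}+\mathrm{const}.\tag{3.1}$$

We let $K_x$ be the energy of the core holes at $x$ for the matrix $\mathsf G_0$, plus an operator $K_x^{\mathfrak v}$ on the virtual electrons. At this stage $K_x^{\mathfrak v}$ is arbitrary, subject to Hypothesis 2.1 A.

**Proposition 3.1.** *There are $U,\theta,\gamma,p>0$, independent of $L$ and $K_x^{\mathfrak v}$, such that*
$$D=H_{\rm Hub}+\theta\sum_xQ_x+\sum_xK_x^{\mathfrak v}\tag{3.2}$$
*satisfies the assumptions on $D$ in Theorem 2.3.*

This is a quantitative form of flat-band ferromagnetism. The rewriting as a sum of squares in Step 2 is familiar for projected Hubbard models ([TPTH16]).

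**Proof.** *(Step 1)* In the new basis, $\pi_m$ is a combination of singlet pair creation operators. Each of them annihilates $\Omega$, because all the up orbitals in $\ell^2(\Gamma)$ are filled. So $\sum\pi_m^*\pi_m$ is a sum of normal terms independent of $\xi$.

For such a term, we take for $X$ the union of shortest paths from the site of $m$ to the four sites involved. We take for $j$ the corresponding current, and $\tau=|j|$. The hopping $\lambda^2\mathsf G_1$ of the holes and the operators $Q_x$ are also normal. Thus $D=K+Z$ with
$$\|Z\|_{\kappa_1}\le C(\lambda^2+U+\theta).$$
Decreasing $\lambda$ if necessary, we fix $\lambda$ and $U$ so that this is at most $\delta_1$ for all small $\theta$. From now on constants may depend on $\lambda$ and $U$.

*(Step 2)* Let $\zeta_m$ be the projection of $\delta_m$ on $\ker\mathsf A$, and $p_m=\|\zeta_m\|^2$. Testing against the $f_l$ gives $c\le p_m\le1$. For real $f,f'\in\ker\mathsf A$, put
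$$I(f,f')=\sum_\sigma c^*_\sigma(f)c_\sigma(f')-\langle f',f\rangle,\qquad I_m=I(\zeta_m,\zeta_m).$$
With $\tilde\pi_m=c_\uparrow^*(\zeta_m)c_\downarrow^*(\zeta_m)$, the anticommutation relations give
$$2\tilde\pi_m^*\tilde\pi_m=I_m^2-p_mI_m,\qquad\sum_mI_m=N^{\mathfrak a}-3L^2.$$

Let $n^{\mathfrak c}$ be the total number of core holes, so that $n^{\mathfrak c}\le H_{\rm Hub}$. We have
$$\|(\pi_m-\tilde\pi_m)\Psi\|\le\sum_\sigma\|c_\sigma^*(\delta_m-\zeta_m)\Psi\|,\qquad\sum_{m,\sigma}\|c_\sigma^*(\delta_m-\zeta_m)\Psi\|^2=\langle\Psi,n^{\mathfrak c}\Psi\rangle.$$
It follows that
$$\sum_mp_m^{-1}I_m^2-(N^{\mathfrak a}-3L^2)\le CH_{\rm Hub}.$$
Since $\sum Q_x=N^{\mathfrak a}-3L^2-n^{\mathfrak c}+N^{\mathfrak v}$, we obtain for a small fixed $\theta$
$$D\ge c\Big(K+\sum_mI_m^2\Big).\tag{3.3}$$

*(Step 3)* Fix $\Psi$, and write $\nu(A)=(\sum_z\|A^z\Psi\|^2)^{1/2}$. Then
$$\nu([A,A'])\le\|A\|\nu(A')+\|A'\|\nu(A).$$
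We also have the commutation rule
$$[I(f_1,f_2),I(f_3,f_4)]=\langle f_2,f_3\rangle I(f_1,f_4)-\langle f_4,f_1\rangle I(f_3,f_2).\tag{3.4}$$
Let $a(r)$ be the maximum of $\nu(I(\zeta_l,\zeta_{l'}))$ over corners at graph distance at most $r$ in the kagome lattice.

Consider a triangle with corners $1,2,3$ and inner points $12,13,23$. Projecting its three vectors $\beta$ on $\ker\mathsf A$ gives $\zeta_{12}=\frac\lambda2(\zeta_3-\zeta_1-\zeta_2)$, and the two analogous identities. Hence
$$I(\zeta_2,\zeta_3)+I(\zeta_3,\zeta_2)=I_1+I_2+I_3-2\lambda^{-2}(I_{12}+I_{13}).$$
The commutator of $I_2$ with the left side is $p_2\big(I(\zeta_2,\zeta_3)-I(\zeta_3,\zeta_2)\big)$. Together with (3.3), this gives $a(1)^2\le C\langle\Psi,D\Psi\rangle$.

Apply (3.4) with $f_2=f_3=\zeta_{l''}$, where $l''$ is halfway between $l$ and $l'$. We get $a(2r)\le Ca(r)$, and so $a(r)\le Cr^Ca(1)$.

*(Step 4)* Every $f\in\ker\mathsf A$ equals $\sum_l\langle f_l,f\rangle\zeta_l$, because $\langle\zeta_l,f_{l'}\rangle=\delta_{ll'}$. For an active basis vector these coefficients decay exponentially.

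For a ball $Y$ of radius $r$, put $\mathcal I_Y=\sum I(f,f')^*I(f,f')$, the sum running over the active basis vectors $f,f'$ in $Y$. Step 3 gives
$$\sum_z\mathcal I_{Y+z}\le Cr^CD.$$

Let $2J$ be the number of active orbitals in $Y$. Let $n$ and $S$ be the number and the total spin of the electrons in them. The usual Casimir identity reads
$$\mathcal I_Y=2J(J+1)-2S(S+1)-\tfrac12(n-2J)^2.$$
Since $S\le J-|n-2J|/2$, this is at least $1$ unless $S=J$, in which case it vanishes. Thus $1-P_Y\le K_Y+\mathcal I_Y$, and (2.5) follows. ∎

## 4. The Schrödinger operator on $L^2(\mathbb T)$

Here $a$ is a large parameter and $\mathbb T=\mathbb R^2/aL\mathcal L_0$. The symbol $o(1)$ refers to $a\to\infty$. All estimates are uniform in $L\ge3$.

### 4.1 Construction of the potential

We use identical radial wells, as in [FLW18]. Let $v\le0$ be smooth, radial, nonzero and supported in the unit disc. Let $\varphi>0$ be the normalized ground state of $-\Delta+v$, with energy $-\omega^2<0$.

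Outside the disc, $\varphi$ is a multiple of a Macdonald function, so $\varphi(y)\sim c|y|^{-1/2}e^{-\omega|y|}$. Therefore
$$\varrho(r)=-\int v(y)\varphi(y)\varphi\big(y-(r,0)\big)\,dy\sim c'r^{-1/2}e^{-\omega r},\qquad c'>0.$$
Define $d$ by $e^{-\omega d}=\lambda$, and put $\rho=\varrho(a-d)$.

For a corner $m$, let $y_m=am$. For an inner point $m$ of a triangle with centre $o$, let $y_m=ao+(a-d)(m-o)$. Then:

- neighbouring inner wells are at distance $a-d$;
- a corner is at distance $(a^2+d^2/3)^{1/2}$ from its neighbours, and there $\varrho=(\lambda+o(1))\rho$;
- all other distances are at least $\sqrt3a-C$.

Put $\epsilon_m=(2-2\lambda^2)\rho/|\langle\varphi,v\varphi\rangle|$ at the corners, and $\epsilon_m=0$ elsewhere. We define
$$V_a=\sum_m(1-\epsilon_m)\,v(\cdot-y_m),\qquad h=-\Delta+V_a+\omega^2\quad\text{on }L^2(\mathbb T).$$

### 4.2 A basis of the space attached to the low lying spectrum

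Let $\varphi_m$ be the periodization of $\varphi(\cdot-y_m)$.

**Proposition 4.1.** *There are $c_0,c>0$ such that, for large $a$, the operator $h$ has $9L^2$ eigenvalues which are $o(1)$, and the rest of its spectrum lies above $c_0$. The corresponding spectral space has an orthonormal basis $(e_m)$, compatible with translations, such that*
$$\|e^{c|y-y_m|}(e_m-\varphi_m)\|=o(1),\tag{4.1}$$
$$\rho^{-1}\langle e_m,he_n\rangle=(2-\mathsf A)_{mn}+o(1)\,e^{-c|y_m-y_n|}.\tag{4.2}$$

**Proof.** *(Step 1)* For small $c$, the decay of $\varphi$ gives
$$\langle\varphi_m,\varphi_n\rangle=\delta_{mn}+o(1)e^{-c|y_m-y_n|},\qquad\|e^{c|y-y_m|}h\varphi_m\|\le Ce^{-3\omega a/4}.$$
Thus $\|hf\|=o(1)\|f\|$ on the span of the $\varphi_m$.

Now let $f$ be orthogonal to this span. We apply the IMS formula, with cut-offs equal to $1$ within distance $a/6$ of a well and vanishing beyond $a/3$. The localization error is $O(a^{-2})\|f\|^2$. The squared overlaps of the localized pieces with the ground states of their wells add up to $o(1)\|f\|^2$. The gap of $-\Delta+v$, and the bound $h\ge\omega^2$ away from the wells, give $\langle f,hf\rangle\ge c_0\|f\|^2$. The first assertion follows by min-max.

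*(Step 2)* Let $\Pi$ be the low spectral projection and $\Pi^\perp=1-\Pi$. We use the Combes–Thomas estimate. For $|z|=c_0/2$, the resolvent $(h-z)^{-1}:L^2\to H^1$ stays uniformly bounded after conjugation by $e^F$, for every complex $F$ with small Lipschitz constant. By contour integration, the same holds for $\Pi$, $h\Pi$ and $h^{-1}\Pi^\perp$.

Since $\varphi_m-\Pi\varphi_m=(h^{-1}\Pi^\perp)h\varphi_m$, the vectors $\Pi\varphi_m$ satisfy (4.1). For the same reason,
$$\langle\Pi\varphi_m,h\Pi\varphi_n\rangle=\langle\varphi_m,h\varphi_n\rangle+O\big(e^{-3\omega a/2}e^{-c|y_m-y_n|}\big).$$

*(Step 3)* We unfold the torus and write $v_l=v(\cdot-y_l)$. Then
$$h\varphi_n=\sum_{l\ne n}v_l\varphi_n-\sum_l\epsilon_lv_l\varphi_n,\qquad|\langle\varphi_m,v_l\varphi_n\rangle|\le Ce^{-\omega(|y_m-y_l|+|y_l-y_n|)}.$$
In the first sum, the terms where $l=m$ is a neighbour of $n$ give $-\varrho(|y_m-y_n|)$. For all the others, the length in the exponent is at least $\sqrt3a-C$. In the second sum, the terms $l=m=n$ give $(2-2\lambda^2)\rho$ at the corners. The remaining terms of both sums add up to $o(\rho)e^{-c|y_m-y_n|}$.

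So the $\Pi\varphi_m$ also satisfy (4.2). We orthonormalize them by the inverse square root of their Gram matrix. Its power series converges in exponentially weighted norm, so both estimates persist with a smaller $c$. ∎

### 4.3 Localization of the excited states

We must distribute $\operatorname{Ran}\Pi^\perp$ among the sites. We do this at the price of adding auxiliary states, which will be removed in Section 5.

Write $y=a(t_1b_1+t_2b_2)$. Let $O_x=\{|t_1-x_1|<1,\ |t_2-x_2|<1\}$. Choose translates $\chi_x\in C_0^\infty(O_x)$ of a fixed function of $t$, with $\sum\chi_x^2=1$. Put
$$\tilde h=h\Pi^\perp+\Pi\ge c(1-\Delta).$$

We take $\mathfrak v_x=L^2(O_x)$. Let $k_x$ be the operator defined by the form of $\tilde h$ on $H_0^1(O_x)$, and let $k=\bigoplus k_x$. Define
$$K_x^{\mathfrak v}=\rho^{-1}\mathrm d\Gamma(k_x).$$
The $n$th Dirichlet eigenvalue of $O_x$ is at least $cn/a^2$. The Pauli principle therefore gives
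$$K_x^{\mathfrak v}\ge c_1\rho^{-1}\big(N_x^{\mathfrak v}+a^{-2}(N_x^{\mathfrak v})^2\big).\tag{4.3}$$
For large $a$, Hypothesis 2.1 A holds with $M_x=c_1\rho^{-1}N_x^{\mathfrak v}+(N_x^{\mathfrak v})^2$.

The map $Jf=(\chi_x\Pi^\perp f)_x$ embeds $\operatorname{Ran}\Pi^\perp$ isometrically in $\bigoplus\mathfrak v_x$. Put $\Theta=1-JJ^*$, and call the states in $\operatorname{Ran}\Theta$ *auxiliary*. We extend the excited part of $h$ by
$$h^{\mathfrak v}=JhJ^*+\Theta k\Theta.$$

**Proposition 4.2.** *The blocks of $k-h^{\mathfrak v}$ satisfy*
$$\|(k-h^{\mathfrak v})_{xz}\,k_z^{-1/2}\|\le Ca^{-1}e^{-\kappa_2|x-z|}.$$

**Proof.** Put $\Xi=kJ-J\tilde h$. Then
$$k-h^{\mathfrak v}=\Xi J^*+J\Xi^*\Theta,\qquad(\Xi f)_x=1_{O_x}[\tilde h,\chi_x]\Pi^\perp f,$$
$$[\tilde h,\chi_x]=-[\Delta,\chi_x]+[(1-h)\Pi,\chi_x].$$
The first commutator is a differential operator of order one, with coefficients $O(a^{-1})$. The second is $O(a^{-1})$ on $L^2$, also with exponential weights. To see this, conjugate $(1-h)\Pi$ by $e^{za\chi_x}$ and apply Cauchy's inequality in $z$.

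All the other factors are local, or bounded on $L^2$ and $H^1$ with exponential weights. The estimate follows from $\operatorname{dist}(O_x,O_z)\ge ca(|x-z|-C)$. ∎

## 5. The reduced model

### 5.1 The extended Hamiltonian

We choose
$$\mathcal L=\sqrt a\,\mathcal L_0,\qquad V_0=aV_a(\sqrt a\,\cdot),\qquad g=a\rho U/w(0).\tag{5.1}$$
After a dilation by $\sqrt a$, and up to a constant, $H_L/(a\rho)$ with $V=V_0$ has one-particle part $h/\rho$. In the coordinates $t$, its pair potential is the periodization of
$$\tilde w(t)=\frac U{w(0)}\,w\big(\sqrt a\,(t_1b_1+t_2b_2)\big).$$

We write
$$\tilde w=\varepsilon_aW+w^{\rm sh},\qquad\varepsilon_a=\frac U{w(0)\sqrt a},\qquad W(t)=\big(1+|t_1b_1+t_2b_2|^2\big)^{-1/2}.$$
By Hypothesis 1.1, $w^{\rm sh}$ is uniformly bounded. For each $r>0$ it satisfies
$$|w^{\rm sh}(t)|\le C_r\varepsilon_a|t|^{-3}\ \text{ if }|t|\ge r,\qquad w^{\rm sh}(t)=U+o(1)\ \text{ if }|t|\le r/a.\tag{5.2}$$
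We fix the additive constant in the pair potential by taking $\tilde w_L=\varepsilon_aW_L+w_L^{\rm sh}$. Here $W_L$ is the periodization of mean zero, and $w_L^{\rm sh}$ is the ordinary periodization.

On $\ell^2(\Gamma)\oplus\bigoplus_x\mathfrak v_x$, define the isometry
$$\mathcal V(f,u)=\Big(\sum_mf_me_m+J^*u,\ \Theta u\Big)\in L^2(\mathbb T)\oplus\bigoplus_x\mathfrak v_x.$$
Functions of $t$ act on the target by multiplication. Let $\mathcal V_x$ be the restriction of $\mathcal V$ to the orbitals of the site $x$. We measure distances in $t$ with the $\ell^1$ metric of the torus. Sections 3.1 and 4 give
$$\|e^{\kappa_2|t-x|}\mathcal V_x\|\le C.\tag{5.3}$$

Let $h^{\rm low}=(\langle e_m,he_n\rangle)$. On $\mathcal F$ we define
$$\hat H=\rho^{-1}\mathrm d\Gamma(h^{\rm low}\oplus h^{\mathfrak v})+\sum_{i<j}\big((\mathcal V\otimes\mathcal V)^*\,\tilde w_L\,(\mathcal V\otimes\mathcal V)\big)_{ij}-(2+U-\theta)N.$$
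This operator conserves the number of auxiliary electrons. On the $N$-electron states with no auxiliary electron, it is unitarily equivalent to $H_L/(a\rho)$ plus a constant.

### 5.2 The Coulomb term and the remainder

**Proposition 5.1.** *There is $\mathcal C$ satisfying Hypothesis 2.1 B such that, with $D$ given by (3.2),*
$$\hat H=\mathrm{const}+D+\alpha H_C+R,$$
*where $0\le\alpha=o(1)$, $R$ is symmetric and $\|R\|_{\kappa_1}=o(1)$.*

**Proof.** *(Step 1)* We first explain how operators are turned into terms. We split them into blocks according to the sites and to the summands $\mathfrak c,\mathfrak a,\mathfrak v$.

A two-particle block moves one electron from $x'$ to $x$ and one from $z'$ to $z$. We take $Y=\{x,x',z,z'\}$. The set $X$ is the union of a shortest path from $x'$ to $x$ and one from $z'$ to $z$. The function $j$ is the current along these paths, and $\tau=|j|$.

The block does not act on the spins, so its second quantization commutes with $\mathcal G_X$. We may take $s=2+|x-x'|+|z-z'|$, which does not depend on $|x-z|$. Since $N_Y^2\le C(1+M_Y)$, the norm $|\cdot|$ of this term is at most $C$ times the operator norm of the block. One-particle blocks are treated in the same way.

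Write $\langle t\rangle=1+|t|$. Suppose that a function $F(t,t')$ satisfies
$$|F(t,t')|\le C\langle t-x\rangle^5\langle t'-z\rangle^5\langle x-z\rangle^{-3}.\tag{5.4}$$
Then (5.3) gives
$$\|(\mathcal V_x\otimes\mathcal V_z)^*F\,(\mathcal V_{x'}\otimes\mathcal V_{z'})\|\le C\langle x-z\rangle^{-3}e^{-(\kappa_1+1)(|x-x'|+|z-z'|)}.\tag{5.5}$$
For fixed $x$, this is summable against $e^{\kappa_1s}$, uniformly in $L$, because the dimension is two.

*(Step 2)* We treat the one-particle part. By (4.2), replacing $h^{\rm low}/\rho$ by $2-\mathsf A$ costs $o(1)$ in $\|\cdot\|_{\kappa_1}$.

For a block $b$ of $k-h^{\mathfrak v}$, the Cauchy–Schwarz inequality gives
$$\rho^{-1}\|\mathrm d\Gamma(b)\Psi\|\le\|bk^{-1/2}\|\,\big\|(\rho^{-1}N_Y^{\mathfrak v})^{1/2}K_Y^{1/2}\Psi\big\|\le C\|bk^{-1/2}\|\,\|G(0)\Psi\|.$$
By Proposition 4.2, replacing $h^{\mathfrak v}$ by $k$ also costs $o(1)$. The operator $(2+U)N^{\mathfrak v}$ has norm $O(\rho)$ as an interaction.

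*(Step 3)* We treat $w_L^{\rm sh}$. It is $O(\langle t\rangle^{-3})$, so $w_L^{\rm sh}(t-t')$ satisfies (5.4). We compare its blocks with those of the Hubbard repulsion $U\sum_m|\delta_m\otimes\delta_m\rangle\langle\delta_m\otimes\delta_m|$.

By (4.1) and (5.2),
$$w_L^{\rm sh}(t-t')\,e_m\otimes e_n=U\delta_{mn}\,e_m\otimes e_n+o(1)\quad\text{in }L^2.$$
So the difference of the blocks is $o(1)$ if no incoming orbital is virtual. By taking adjoints, the same holds if no outgoing orbital is virtual.

In the remaining case the Hubbard block vanishes, and both the block and its adjoint require $N_Y^{\mathfrak v}\ge1$. On such states (4.3) gives $N_Y^2\le Ca\sqrt\rho\,G(0)$. The term therefore again has norm $o(1)$.

These bounds are uniform, and (5.5) controls the tails of the sums. Hence replacing $w_L^{\rm sh}$ by $U\sum n_{m\uparrow}n_{m\downarrow}$ costs $o(1)$. By (3.1), we have now accounted for $D$.

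*(Step 4)* We treat $W_L$. After a linear change of variables, $\widehat W(p)$ is a positive multiple of $e^{-|p|}/|p|$. The second derivatives of $W_L$ are the periodizations of those of $W$, so they are $O(\langle t\rangle^{-3})$.

Let $\mathcal C_0$ have kernel $W_L(x-z)$. Its Fourier multiplier is $\sum_{n\in\mathbb Z^2}\widehat W(p+2\pi n)$, with the term at the origin omitted. It follows that $\mathcal C_0\ge0$, and that $\nabla\mathcal C_0$ is bounded on $\ell^2$. The numbers $W_L(0)$ and $\sum_xW_L(x)$ are bounded for the same reason. The bound on the second derivatives shows that $\nabla\mathcal C_0\nabla^*$ is bounded on $\ell^1$. We may thus take $\mathcal C=\mathcal C_0/C_1$ for a constant $C_1$.

In the blocks with outgoing sites $x,z$, we use the expansion
$$W_L(t-t')=W_L(x-z)+(t-x)\cdot\nabla W_L(x-z)+(t'-z)\cdot\nabla W_L(z-x)+F.\tag{5.6}$$
Here $\nabla$ is still the forward difference, and $t-x$, $t'-z$ denote shortest representatives. By Taylor's formula, $F$ satisfies (5.4). So $F$ gives an interaction of bounded norm.

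Since $\mathcal V$ is an isometry, the first term of (5.6) gives
$$\tfrac12\sum_{x,z}W_L(x-z)N_xN_z-\tfrac12W_L(0)N.$$
This is $C_1H_C$, plus a constant and a bounded multiple of $N$.

Put $\mathsf d_{xx'}^{\,i}=\mathcal V_x^*(t_i-x_i)\mathcal V_{x'}$. By (5.3), its norm is at most $Ce^{-(\kappa_1+1)|x-x'|}$. Let $e(x,i)$ be the edge leaving $x$ in the direction $i$. As $\nabla\mathcal C_0$ annihilates constants, the two middle terms of (5.6) give
$$\sum_{x,x',i}\mathrm d\Gamma(\mathsf d_{xx'}^{\,i})\Big(C_1E_{e(x,i)}-\nabla_iW_L(x-x')\Big).$$
These are terms of degree at most one in $\xi$, once we increase $\tau(e(x,i))$ and $s$ by one. The inequality $N_Y(1+|\xi_e|)\le CG(\xi)$ shows that they form an interaction of bounded norm. The translation of $\xi$ in their adjoints costs only a factor $s$.

Multiplying by $\varepsilon_a$, we obtain $\alpha=C_1\varepsilon_a$ and a remainder of norm $O(\varepsilon_a)$. The total remainder is a symmetric operator, so we may represent it by $\frac12(R+R^\dagger)$. ∎

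### 5.3 The ground states

**Proof of Theorem 1.2.** *(Step 1)* The coupling $g$ in (5.1) is positive and continuous in $a$, and tends to zero as $a\to\infty$. Every sufficiently small $g$ is therefore obtained from an $a$ for which Proposition 5.1 gives $\alpha\le1$ and $\|R\|_{\kappa_1}\le\varepsilon_0/2$, for all $L$.

If $V\ne V_0$, we add $\mathrm d\Gamma(\mathcal V^*V'\mathcal V)$ to $\hat H$, where $V'$ is the dilation of $(V-V_0)/(a\rho)$. By (5.3), its norm as an interaction is at most $C\delta/(a\rho)$. We choose $\delta$ so that this is at most $\varepsilon_0/2$.

Proposition 3.1 and Theorem 2.3 now apply. The ground states of $\hat H$ on $\mathcal F$ form one isolated multiplet, with the particle number and the spin of $\Omega$:
$$N=(2\cdot6+3)L^2=15L^2,\qquad S=\tfrac32L^2.$$

*(Step 2)* It remains to show that this multiplet contains no auxiliary electron. Let $w^0(t)=U\,1_{\{|t|\le a^{-1/2}\}}$. In the definition of $\hat H$, replace $\tilde w_L$ by
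$$(1-\vartheta)\,w^0+\vartheta\,\tilde w_L,\qquad0\le\vartheta\le1.$$
The function $w^0$ satisfies (5.2). So, for $a$ large, Proposition 5.1 and Step 1 apply to every $\vartheta$.

At fixed $L$ and $N$, the Hamiltonian depends on $\vartheta$ through a bounded perturbation. Its isolated ground multiplet therefore varies continuously. The number of auxiliary electrons commutes with the Hamiltonian and the spin. It is thus a fixed integer on the multiplet, and this integer does not depend on $\vartheta$.

At $\vartheta=0$, all interactions involving an auxiliary electron are nonnegative. Each such electron also has one-particle energy at least $c/\rho-C>0$, while the energy of the other electrons among themselves is unchanged. A ground state on $\mathcal F$ therefore contains no auxiliary electron, and the integer is zero.

At $\vartheta=1$, the ground multiplet thus lies in the invariant subspace on which $\hat H$ is equivalent to $H_L/(a\rho)$ plus a constant. It is consequently the whole ground space of $H_L$. ∎
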